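# The $c=1$ string at the self-dual radius and the Euler characteristic of moduli space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polyakov's path integral for the two-dimensional bosonic string couples Liouville theory at central charge 25 to a free boson and integrates over the moduli space of Riemann surfaces. Matrix quantum mechanics predicts that, for a boson on the circle of self-dual radius, the genus $g$ partition function is the orbifold Euler characteristic of $\mathcal M_g$. We prove this in every genus for the probabilistic construction of the path integral. We also prove that the amplitudes with any number of boundaries are the correlators of the Gaussian unitary ensemble. The proof turns a null vector equation into the loop equations of the matrix model by integrating it by parts over moduli space.

## 1. Introduction

### 1.1. Overview

Polyakov introduced Liouville conformal field theory (LCFT) in order to sum over surfaces [Pol81]. The conformal bootstrap, proved by Guillarmou, Kupiainen, Rhodes and Vargas [GKRV20, GKRV21], solves LCFT on a fixed Riemann surface. A string amplitude is an integral of this solution over moduli space, and the bootstrap formulae do not evaluate that integral.

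The basic example is the $c=1$ string, whose matter field is one free boson. Its partition function was constructed in every genus, and shown to be finite, in [GRV19]. Its value was predicted from matrix quantum mechanics by Gross and Klebanov [GK90]. Distler and Vafa [DV91] observed that at the self-dual radius the prediction is the Harer–Zagier formula
$$\chi(\mathcal M_g)=\frac{B_{2g}}{2g(2g-2)} .$$
The same numbers govern the topological string near a conifold point [GV95]. In this paper we derive them from the path integral.

### 1.2. Probabilistic definition of the string amplitudes

Let $\Sigma$ be a compact connected Riemann surface of genus $g$ with $n\ge0$ labelled boundary circles. Let $X$ be its double, with $X=\Sigma\sqcup\bar\Sigma$ if $n=0$. Let $h$ be a conformal metric which is smooth on $X$, with scalar curvature $K_h$. The integrand has three factors.

**Liouville theory.** We take $\gamma=Q=2$. Let $\phi$ be the Neumann Gaussian free field (GFF) plus a constant $c$. Let $A$ and $L$ be the critical chaos measures $e^{2\phi}dv_h$ on $\Sigma$ and $e^{\phi}d\ell_h$ on $\partial\Sigma$. For $\mu>0$ set
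$$\langle G\rangle=N(h)\int_{\mathbb R}\mathbb E\Big[G(\phi)\,e^{-\frac1{2\pi}\int K_h\phi\,dv_h-\mu A(\Sigma)}\Big]dc,\qquad N(h)=\Big(\frac{\mathrm{Vol}_h}{\det'\Delta_h}\Big)^{1/2}.$$

**Matter.** The target is $\mathbb R/2\pi\mathbb Z$ and the action is $\mathcal E(u)=\frac1{4\pi}\int|du|^2$. This is the self-dual radius. For $n\geq1$ and labels $a\in\{0,1\}^n$ set
$$M_a=\det(\Delta_{\rm Dir})^{-1/2}\sum_u e^{-\mathcal E(u)},$$
where $u$ runs over harmonic maps equal to $\pi a_j$ on the $j$-th boundary. For $n=0$ set $M=N(h)\sum_u e^{-\mathcal E(u)}$, summing over harmonic maps modulo constants.

**Ghosts.** Let $\omega$ be a basis of holomorphic differentials on $X$. Let $\Omega(\omega)$ be the image of $(\det\omega)^{13}$ under the Mumford isomorphism, normalised over $\mathbb Z$ [Mum77, BM86]. It is a top form on the moduli space of $X$, and we restrict it to the real locus:
$$\mathcal G=|\Omega(\omega)|\,\mathcal Q^{13/2},\qquad \mathcal Q=\frac{\det'\Delta_X}{\mathrm{Vol}(X)\,\det\big(i\int\omega_i\wedge\bar\omega_j\big)}.$$
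If $X$ is disconnected we take the product over its components. This is the Faddeev–Popov determinant in the form of Belavin and Knizhnik [BK86].

The central charges $25$, $1$ and $-26$ add up to zero, so the product is independent of $h$. Write $\ell_j$ for the $L$-length of the $j$-th boundary and $\lambda_j=(-1)^{a_j}\ell_j$. Define
$$Z_g(\mu)=\int_{\mathcal M_g}\mathcal G\,M\,\langle1\rangle,\qquad 
\omega_{g,n}(k_1,\dots,k_n)=\sum_a\int\mathcal G\,M_a\Big\langle\prod_j\ell_j\,e^{-ik_j\lambda_j}\Big\rangle ,\quad k_j\in\mathbb R.$$
Integrals over moduli are orbifold integrals. For the annulus the factors $\ell_j$ are read as marked points (Section 3.1).

### 1.3. Main results

**Theorem 1.1.** *There are constants $\mathsf a,\mathsf b>0$ such that for all $g\ge2$ and $\mu>0$,*
$$Z_g(\mu)=\mathsf a\,\mathsf b^{\,g}\,|\chi(\mathcal M_g)|\,\mu^{2-2g}.$$

The two constants reflect the usual freedom in the path integral, namely its overall normalisation and the unit of the string coupling. We do not compute them. They drop out of ratios such as $Z_2Z_4/Z_3^2=147/50$.

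Let $W_{g,n}(x_1,\dots,x_n;\tau)$ be the genus $g$ connected correlators of the resolvent of the Gaussian unitary ensemble with 't Hooft parameter $\tau$. With $\mathsf y(x)=\sqrt{x^2-4\tau}$, they are determined [Eyn16] by $W_{0,1}=(x-\mathsf y)/2$ and the loop equations
$$\mathsf y(x)W_{g,n+1}(x,J)=W_{g-1,n+2}(x,x,J)+\sum{}'\,W_{g_1,|I|+1}(x,I)\,W_{g-g_1,n-|I|+1}(x,J\setminus I)+\sum_j\mathcal D_jW_{g,n}.\tag{1.1}$$
Here $J=(x_1,\dots,x_n)$, the sum $\sum'$ omits the terms containing $W_{0,1}$, and
$$\mathcal D_jW=\partial_{x_j}\frac{W(x,J\setminus x_j)-W(J)}{x-x_j}.$$
For $\tau<0$ we evaluate them on the real line, with $\mathsf y>0$.

**Theorem 1.2.** *There are constants $\mathsf a',\mathsf b',\mathsf c',\tau_1>0$ such that for all $g\ge0$ and $n\ge1$ with $(g,n)\ne(0,1)$,*
$$\omega_{g,n}(k_1,\dots,k_n)=\mathsf a'\,\mathsf b'^{\,g}\,\mathsf c'^{\,n}\,(-1)^{g+n+1}\,W_{g,n}(k_1,\dots,k_n;-\tau_1\mu).$$

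Other radii, including the non-compact boson, are not treated here.

### 1.4. Relation to earlier work

In physics the prediction was checked from the path integral on the torus [BeKl90], and low genus scattering amplitudes were checked numerically [BRY19]. Collier, Eberhardt and Rodriguez [CER26] recently described $c=1$ strings by a matrix integral, at the physics level of rigour. In mathematics, the integral over moduli was computed for the annulus with $\gamma<2$ in [Wu22, ARS22].

Several ideas below come from elsewhere.

- Loop equations for strings with Dirichlet boundaries, and their link with degenerate boundary fields, are due to Kostov [Kos92, Kos04].
- Belavin and Al. Zamolodchikov [BZ06] used null vectors to reduce integrals over moduli to boundary terms in genus zero.
- Our Liouville null vector equation comes from Sheffield's quantum zipper [She16], in the form proved by Ang [Ang23]. The matter equation is the one underlying [Dub09].
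- Lemma 5.1 is a form of the Virasoro equivariance of the Mumford isomorphism [ADKP88, BS88]. See [BJ25] for the role of the ghosts in conformal welding.

## 2. Outline of the proof

### 2.1. A conserved current on moduli space

Divide one boundary circle, the *root*, into two arcs by points $x,y$. Give the arcs the matter values $0,\pi$ and the boundary cosmological constants $ik,-ik$. With suitable insertions at $x$ and $y$, the Liouville and matter correlators satisfy second order equations in $x$. These equations are adjoint to each other with respect to $\mathcal G$ (Section 5). Green's formula then says that a total flux vanishes.

### 2.2. The two fluxes

One flux arises where $x$ meets $y$. It is a universal function $\kappa(k)$ times $\omega_{g,n+1}$ (Section 6). The other arises where both points lie on a long thin strip of the surface, and it is quadratic in the amplitudes (Section 7). Both are computed from the behaviour of the Liouville semigroup at the bottom of its spectrum (Section 4).

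Equating the fluxes gives a recursion of the form (1.1) with unknown coefficients. The symmetry of $\omega_{0,2}$ and $\omega_{0,3}$ determines these coefficients. Finally $Z_g$ is recovered by shrinking a boundary (Section 8).

### 2.3. Notations and conventions

A constant is *universal* if it depends neither on the surface nor on its topology. The symbol $p_T$ denotes the centred Gaussian density of variance $2T$. We fix the conjugate exponents $p=5/4$ and $q=5$. The *potential* $V$ is $\mu A$ plus the boundary lengths multiplied by their cosmological constants. These constants are imaginary, so $|e^{-V}|=e^{-\mu A}$.

## 3. Amplitudes and their gluing

### 3.1. Critical chaos and marked points

We use the following standard facts [DRSV14, HRV18, Pow21]. The measures $A$ and $L$ are local, non-atomic and conformally covariant. Adding a continuous function $f$ to $\phi$ multiplies them by $e^{2f}$ and $e^f$. The area of an interior ball has finite moments of every order less than 1, including negative orders.

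Under $\mathbb E_c$, let $\phi$ be the field on the unit half-disc $\mathbb D^+$ with mean $c$ and covariance $-\log|z-w||z-\bar w|$. Write
$$\phi(e^{-u+i\theta})-2u=c_u+\psi_u(\theta).$$
Then $c_u$ is a Brownian motion with variance 2 and drift $-2$. The process $\psi$ is an independent stationary Ornstein–Uhlenbeck process, whose one-time law we call $\mathbf P$.

We also use the description of the critical measure rooted at a point [DRSV14, Pow21]. Weight the law of $\phi$ by $L(dp)$ and centre the half-disc at $p$. Given $(c_0,\psi_0)$, the law of the field in the half-disc is then replaced by a constant multiple of
$$e^{c_0}\lim_{H\uparrow\infty}(H-c_0)\,\mathbb P^H\,dp .\tag{3.1}$$
Under $\mathbb P^H$ the process $H-c_u$ is a three-dimensional Bessel process, and $\psi$ is unchanged. The limit is increasing. The same statement holds for $A$ in a disc.

Formula (3.1) defines insertions of weight one, called *marks*, such that $\langle B(p)G\rangle dp=\langle G\,L(dp)\rangle$, and similarly in the bulk. The Mumford form of a pointed curve satisfies $\Omega_{m+1}=\pm\Omega_m\wedge dp$. Hence integrating over one more mark inserts a length or an area.

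We view $\omega_{g,n}$ as an integral over surfaces with one mark on each boundary. This also defines it for the annulus. The disc is defined with three marks. Adding a fourth mark and forgetting an old one shows that, as in the other topologies, the marks are uniformly distributed given the lengths. Thus the disc defines an even function $\omega_{0,1}$ up to an additive constant, and $-\omega_{0,1}''$ is the Fourier transform of a positive measure.

### 3.2. Gluing

Cut $\Sigma$ along circles of length $2\pi$ and arcs of length $\pi$, near which $h$ is a flat product. The trace of $\phi$ on a cut is written $c+\psi$. For a piece $S$ with traces $\varphi$ define
$$\mathcal A_S[G](\varphi)=\det(\Delta_S)^{-1/2}\,e^{-\frac1{4\pi}\langle\varphi,(D_S-D)\varphi\rangle}\,\mathbb E\big[G\,e^{-\frac1{2\pi}\int_SK_h\phi}\,\big|\,\varphi\big].$$
Here $\Delta_S$ has Dirichlet conditions on the cuts. The operators $D_S$ and $D$ are the Dirichlet-to-Neumann maps of $S$ and of half-infinite flat ends.

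We use the free field part of the gluing theorem [GKRV21, GRW24], which does not involve $\gamma$:
$$\Big\langle\prod_SG_S\Big\rangle=C_0\,C_1^{\#\text{circles}}\,C_2^{\#\text{arcs}}\int\prod_S\mathcal A_S[G_Se^{-\mu A}]\prod_{\rm cuts}dc\,d\mathbf P ,\tag{3.2}$$
with universal constants. It combines the Markov property with the determinant formula of [BFK92].

A *neck* is a flat strip or cylinder. For a strip of length $T$ we have $\mathcal A[e^{-V}]=Ce^{T/24}K_T$. Here $K_T(c,\psi;c',\psi')$ is the kernel, with respect to $dc'\,d\mathbf P$, of the *driftless* process $(c_u,\psi_u)$ weighted by $e^{-V}$. For a cylinder the prefactor is $e^{T/12}$ and $c_u$ has variance 1.

The kernel of $\psi$ alone is the Mehler kernel, which tends to 1 in every $L^r(\mathbf P\otimes\mathbf P)$ with $r<\infty$. All necks will have length at least $T_0$, chosen so large that this kernel is bounded in $L^{2q}$.

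Let $S$ range over a compact family of pieces, possibly with boundary insertions $B_\beta=e^{\beta\phi/2}$ away from the cuts. For every $R>0$,
$$\|\mathcal A_S[e^{-V}]\|_{L^p(\mathbf P)}\lesssim \exp\Big(\sigma c_1-R(c_1)_+-\epsilon\sum_j(c_j-c_1)^2\Big),\qquad \sigma=-\chi(\text{double of }S)+\tfrac12\sum\beta .\tag{3.3}$$
If two insertions approach each other, their free field singularity is factored out first.

To see (3.3), note that $D_S-D$ is smoothing and $D_S$ is positive off the constants. So the Gaussian factor lies in $L^r$ for $r<2$, with the stated decay in $c_j-c_1$. Gauss–Bonnet gives $e^{\sigma c_1}$. The negative moments of the area of one ball give $e^{-R(c_1)_+}$, by Hölder's inequality.

The matter obeys the same gluing formula. For the determinants this follows from $\det'\Delta_X=\det'\Delta_{\rm Neu}\det\Delta_{\rm Dir}$. The zero mode on a circle now lies in $\mathbb R/2\pi\mathbb Z$. On an arc it is replaced by an integer $m$, the field varying by $\pi m$ along the arc. Pieces have bounded amplitudes in $L^p$. A strip contributes $Ce^{T/24-m^2T/4}$ times a Mehler kernel. A cylinder contributes $Ce^{T/12}$ times a Mehler kernel and the heat kernel of the circle.

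### 3.3. The ghosts near the boundary of moduli space

The moduli space of stable marked bordered surfaces is compact [Liu20]. We cover it by finitely many plumbing charts.

In a chart, the surface consists of pieces depending on bounded parameters $t$, caps around the marks, and necks of lengths $T_e$. The parameters $t$ include the twists. A neck is a strip, a cylinder, or a *boundary cylinder* ending on an unmarked boundary circle. We count the edges of the caps as cuts. Stability then says that $\sigma\ge1$ for every piece.

**Lemma 3.1.** *In a chart,*
$$\mathcal G=\mathcal G_0\prod_{\rm strips}e^{-T_e/12}\prod_{\rm cylinders}e^{-T_e/6}\;dT\,dt$$
*with $\mathcal G_0$ bounded. Let the length of one strip or boundary cylinder tend to infinity, and remove its exponential factor. Then $\mathcal G/dT_e$ converges to a constant times the ghost density of the cut surface, in which each end of the neck has become a mark. The constant depends only on the kind of neck and on whether it separates $X$.*

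*Proof.* Let $q_e=e^{-l_e+i\theta_e}$ be the plumbing parameters of $X$, and let $\omega$ be a holomorphic frame of the Hodge bundle near the stable curve. Since $K_{\overline{\mathcal M}}=13\lambda+\psi-2\delta$, the form $\Omega$ is a unit times $\bigwedge_e q_e^{-2}dq_e\wedge dt$. Its leading coefficient at $q_e=0$ and the Mumford form of the normalisation trivialise the same line bundle over $\mathbb Z$. Hence they agree up to sign.

Let $\mathcal T=\sum_{\rm trees}\prod_{e\notin{\rm tree}}l_e$, the sum running over spanning trees of the dual graph. Apply (3.2) to the free field on $X$, with one zero mode fixed. Compare with the Gaussian measure in which the $\psi$'s are independent and the zero modes are coupled by the heat kernels of the necks. Jensen's inequality gives $N_X^2\gtrsim\mathcal T^{-1}\prod e^{l_e/6}$.

Next, the squared norm of $\sum a_i\omega_i$ is at least a constant times $|a|^2+\sum_el_e|\mathrm{res}_e\sum a_i\omega_i|^2$. By the matrix-tree theorem the Gram determinant is $\gtrsim\mathcal T$. Thus $\mathcal Q\lesssim\prod e^{-l_e/6}$, and each neck of $X$ contributes $e^{l_e-13l_e/12}dl_e$. This is the bound.

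When a single $l_e$ tends to infinity, the Mehler kernel tends to 1. So $N_X^2$ is asymptotic to $Ce^{l_e/6}$ times its value on the capped surface, with an extra factor $1/l_e$ if the node is non-separating. In that case the Gram determinant gains a factor $Cl_e$, and otherwise it converges. This gives the limit. ∎

The exponentials of Lemma 3.1 cancel the factors $e^{T/24}$ and $e^{T/12}$ of Liouville theory and matter exactly. We omit all of them from now on.

## 4. The Liouville semigroup at $\gamma=2$

### 4.1. Long necks

We state the result for strips. For cylinders, replace $T$ by $T/2$ in $p_T$ and $r_T$. Norms are taken in the $\psi$ variables. Set
$$r_T(D)=\frac{D\,e^{-D^2/4T}}{2\sqrt\pi\,T^{3/2}}.$$

**Proposition 4.1.**

1. *For $T\ge T_0$,*
$$\|K_T(c,c')\|_q\lesssim p_T(c-c')\min\Big(1,\frac{(1+|c|)(1+|c'|)}T\Big).\tag{4.1}$$
2. *The limit $\Psi(c,\psi)=\lim_H(H-c)\mathbb E^H[e^{-V}]$ on the half-infinite strip exists in $L^q$, and $\|\Psi(c)\|_q\lesssim1+|c|$.*
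3. *Fix $c$ and let $T\to\infty$ with $D/\sqrt T$ in a compact subset of $(0,\infty)$. Then $K_T(c,-D)/r_T(D)\to\Psi(c,\psi)$ and $K_T(c,D)/r_T(D)\to0$ in $L^q$.*
4. *If $T\to\infty$ with $c,c'\le-\epsilon T$, then $K_T(c,c')/p_T(c-c')\to1$ in $L^q$.*

By (3.1), $\Psi$ is a universal multiple of the amplitude of a cap with a mark.

*Proof.* The kernel is $p_T(c-c')$ times the Mehler kernel times the conditional expectation of $e^{-V}$. Fix the bridge $c_u$. For any unit interval $J$, the area is at least $e^{2\min_Jc}$ times a functional of $\psi$ with all negative moments. By Hölder's and Minkowski's inequalities,
$$\|K_T(c,c')\|_q\lesssim p_T(c-c')\,\mathbb E[w],\qquad w=1\wedge\inf_Je^{-\min_Jc}.$$

We may assume $|c|+|c'|\le T$, since otherwise (4.1) follows from $w\le1$. The maximum $c^*$ of the bridge satisfies
$$\mathbb P(c^*<H)=1-e^{-(H-c)(H-c')/T},\qquad H\ge c\vee c'.$$
Given $c^*$ and its location, the two sides are Bessel bridges. One of them lasts at least $T/2$. Taking for $J$ its first unit of time gives $\mathbb E[w\mid c^*]\lesssim e^{-(c^*)_+/2}$. Summing over $c^*$ proves (4.1). It also shows that the event $c^*\ge H$ contributes at most $Ce^{-H/4}$ times the right side of (4.1).

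Under $\lim_H(H-c)\mathbb P^H$, the maximum has Lebesgue distribution on $(c,\infty)$ and is followed by a Bessel process. The same bound on $w$ gives (2).

For (3) we may therefore restrict to $c^*<H$, which already gives the second limit. For the first, $p_T(c+D)\,\mathbb P(c^*<H)\sim(H-c)\,r_T(D)$. The conditioned path is a Bessel bridge, and on any $[0,R]$ it converges in total variation to $\mathbb P^H$.

With probability tending to one as $R\to\infty$, uniformly in $T$, this bridge stays below $-u^{1/4}$ on $[R,T]$. The masses which $\psi$ gives to unit segments are stationary and have a positive moment, by Lemma 4.3 below, whose proof uses only (1) and (2). So the potential on $[R,T]$ is small in probability. Since $\psi$ is mixing, (3) follows.

In (4) the bridge stays below $-\epsilon T/2$ with high probability, so the whole potential tends to zero. ∎

We will often use this consequence of (4.1), and its mirror image:
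$$\|K_T(c,c')\|_q\lesssim(1+|c|)^2\,T^{-1/2}\,p_{2T}(c-c').\tag{4.2}$$

**Corollary 4.2.** *The amplitude of any stable type of marked surface with at least one mark on each boundary converges absolutely. In particular $Z_g$ is finite, and $\omega_{g,n}$ and $\omega_{0,1}''$ are smooth.*

*Proof.* Apply Hölder's inequality in (3.2), with pieces in $L^p$, and necks and marks in $L^q$. As $\sigma\ge1$, the bound (3.3) absorbs all polynomials in the zero modes. The integrand is then $\lesssim\prod_eT_e^{-3/2}$. ∎

### 4.2. Local tail estimates

By Girsanov's theorem, if $G$ depends on the field inside the radius $e^{-T}$, and $V_T$ is the potential outside that radius, then
$$\mathbb E_c[e^{-V_T}G\mid\psi_0=\psi]=e^{c-T}\int K_T(c,\psi;c',\psi')\,e^{-c'}\,\mathbb E_{c'}[G\mid\psi']\,dc'\,d\mathbf P(\psi').\tag{4.3}$$
On $\mathbb D^+$ let $\mathsf Z=\int L(du)/u$ and $\mathsf C=\int A(dz)/|z|^2$. Here $A$ and $L$ also denote total masses.

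**Lemma 4.3.** *We have*
$$\mathbb E_c[1\wedge A]\lesssim e^c,\qquad \mathbb E_c[1\wedge(\mathsf Z^2+L^2+\mathsf C)]\lesssim(1+|c|)e^c.$$
*If the integrals are restricted to $\frac12\mathbb D^+$, the same bounds hold for the $L^p$ norms of the conditional expectations given $\psi_0$.*

*Proof.* After rescaling, every half-disc in $\mathbb D^+$ carries the same field plus an independent Gaussian constant, whose law depends only on the radius. We may therefore change the domain by bounded translations and dilations.

*Area.* Let $Q_I=I\times[|I|,2|I|]$ for dyadic intervals $I$. Let $A_I$ be the total area of the boxes above the ancestors of $I$. Then
$$1-e^{-\sum_IA(Q_I)}\le\sum_Ie^{-A_I}\,\big(1\wedge A(Q_I)^{3/4}\big).$$
Apply (4.3) around the centre of $I$, with $e^{-T}\asymp|I|$. The proof of (4.1) needs only one ball of fixed size in each unit segment of the strip, and the ancestors provide these. So the term indexed by $I$ has expectation
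$$\lesssim e^c|I|\int p_T(c-c')\,\frac{(1+|c|)(1+|c'|)}{T}\,e^{-|c'|/2}\,dc'.$$
Each generation contains $O(1/|I|)$ intervals, and $\sum_Tp_T(d)/T\lesssim1/(1+|d|)$. The first bound follows.

*Length.* By (3.1) and Proposition 4.1(2),
$$\mathbb E_c[1\wedge L]\le\mathbb E_c[Le^{-A}]+\mathbb E_c[1-e^{-A}]\lesssim(1+|c|)e^c.$$
The Hilbert transform $\mathcal H$ has weak type $(1,1)$. Hence $\int_{-1}^11\wedge|\mathcal H\nu(y)|^2\,dy\lesssim1\wedge\nu(\mathbb R)$ for every positive measure $\nu$. Apply this to $\nu=L$ and use translation invariance in $y$. This gives the bound for $\mathsf Z$.

*The term $\mathsf C$.* Decompose into annuli and use the first bound:
$$\mathbb E_c[1\wedge\mathsf C]\lesssim\sum_n\mathbb E_c[1\wedge e^{n+c_n}].$$
By Girsanov's theorem the sum equals $e^c\sum_n\mathbb E[1\wedge e^{-b_n}]$, where $b$ is a Brownian motion from $c$ with drift $+1$. This is $\lesssim(1+|c|)e^c$.

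*Conditioning.* On $\frac12\mathbb D^+$, changing $\psi_0$ adds a smooth function $f$ to the field. This multiplies $A$ and $\mathsf Z^2+L^2+\mathsf C$ by at most $Ce^{C\|f\|_{C^1}}$. That factor has all moments. ∎

## 5. Null vector equations

### 5.1. Schiffer variations

Let $w$ be a real analytic coordinate near a boundary point $x$. Remove a small half-disc around $x$ and glue it back by $w\mapsto w-\varepsilon/(w-x)$. This gives a surface $\Sigma_\varepsilon$.

Let $F$ be a correlator of central charge $\mathbf c$, with weight $\Delta$ at $x$. Perform the same surgery on the closed half-plane, with the same metric inside the half-disc. Let $N_\varepsilon$ be the resulting value of $N$ for this disc. We set
$$\delta F=\frac{d}{d\varepsilon}\Big|_{0}F(\Sigma_\varepsilon)\,(N_0/N_\varepsilon)^{\mathbf c}.$$
By the anomaly formula this does not depend on the metric in the half-disc. The operation $\delta$ is a derivation. On the half-plane it is the familiar operator $\sum_j\big(\frac{\partial_j}{x-z_j}+\frac{\Delta_j}{(x-z_j)^2}\big)$.

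Take $x=0$ and change the coordinate to $w+aw^2+bw^3+\cdots$. Expanding the vector field $w^{-1}\partial_w$ and adding the Schwarzian term gives
$$\tilde\delta=\delta-3a\partial_x+\Delta(7a^2-4b)-\tfrac{\mathbf c}2(b-a^2),$$
$$\tilde\partial_x^2=\partial_x^2-2a(2\Delta+1)\partial_x-6\Delta b+4\Delta(\Delta+2)a^2.$$
So the following operators do not depend on the coordinate:

| Operator | $\mathbf c$ | $\Delta$ |
|---|---|---|
| $\partial_x^2+\delta$ | $25$ | $-5/4$ |
| $\partial_x^2-\delta$ | $1$ | $1/4$ |
| $\frac32\partial_x^2+\delta$ | $26$ | $-1$ |

### 5.2. The ghost Ward identity

**Lemma 5.1.** *Assume that $X$ has genus $G\ge1$. Let $F$ have central charge 26, weight $-1$ at $x$ and weight $1$ at its other $m\ge1$ points. Suppose that $F$ is smooth and compactly supported in a chart. Then $\int\mathcal G\,\delta F=0$, where the integral is over the moduli and all the points.*

*Proof.* Normalise $\omega$ on $A$-cycles invariant under the reflection of $X$. Let $(w-w')^{-2}+S/6+\cdots$ be the associated fundamental bidifferential. The classical variational formula for the determinant [Fay92] reads $\delta\log\mathcal Q=-S/3$. Hence, with $f=F\mathcal Q^{13/2}$,
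$$\mathcal G\,\delta F=|\Omega(\omega)|\,\big(\delta f+\tfrac{13}6Sf\big).$$
The operator on the right is the restriction of a holomorphic operator to the real locus. Let $E$ be the result of applying its formal adjoint to 1. We show that $E=0$.

A change of $A$-cycles multiplies $f$ by $d^{13}$, where $d=\det(C\tau+D)$ and $\tau$ is here the period matrix. By Rauch's formula $\delta\tau_{ij}=2\pi i\,\omega_i\omega_j$, it changes $S$ by $-6\,\delta\log d$. So $E$ is unchanged.

Moreover $E$ is also the value on 1 of the adjoint of the invariant operator $\frac32\partial_x^2+\delta$. So $E$ is a quadratic differential in $x$. It has no pole at a marked point $p$, since the singular part of $\delta$ there is the total derivative $\partial_p\circ(x-p)^{-1}$.

Near a stable curve, choose $A$-cycles whose span contains the vanishing cycles. Then $\omega$ and $S$ extend holomorphically [Fay73]. A Schiffer variation at a smooth point preserves the nodes, so it is tangent to the boundary divisor. Its divergence with respect to $\Omega$ is therefore holomorphic. By Hartogs' theorem $E$ extends across the nodes.

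The direct image of the square of the relative dualising sheaf, with simple poles allowed at the marks, is $\Omega^1(\log\partial)$. Thus $E$ is a logarithmic 1-form on $\overline{\mathcal M}_{G,m}$. Such forms inject into $H^1(\mathcal M_{G,m},\mathbb C)$ [Del71]. This group vanishes, because the pure mapping class group has finite abelianisation for $G\ge1$. ∎

### 5.3. Matter and Liouville equations

Let $\Sigma$ have genus $g$, a root boundary, and $n$ further boundaries, with $(g,n)\ne(0,0)$. Each further boundary carries a mark $p_j$, a label $a_j$ and the cosmological constant $(-1)^{a_j}ik_j$. Call this moduli space $\mathcal M$.

Two points $x\ne y$ divide the root into two arcs. One arc receives the label $0$ and the constant $ik$. The other receives the label $1$ and the constant $-ik$. Integrals over $x,y$ include the sum over both assignments and over the $a_j$. Define
$$F=\Big\langle B_{-1}(x)\,B_1(y)\prod_jB(p_j)\;e^{-(V-\mu A)}\Big\rangle .$$
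Its weights at $x$ and $y$ are $-5/4$ and $3/4$.

Let $M$ be the matter partition function with jumps $+\pi$ at $x$ and $-\pi$ at $y$. Its energy is renormalised by removing half-discs of radius $\varepsilon$ and subtracting $\frac14\log\frac1\varepsilon$ for each. It has weight $1/4$ at both points.

**Lemma 5.2.** $(\partial_x^2-\delta)M=0$.

*Proof.* Fix a harmonic map $u$ and expand $\mathcal J=2i\partial_wu$, up to sign, as $(w-x)^{-1}+\alpha+\beta(w-x)+\cdots$. Then $\partial_x\mathcal J=(w-x)^{-2}+S_D/6+\cdots$ is the Bergman kernel of the Dirichlet problem. Hence $\partial_x\alpha=\beta+S_D/6$. Hadamard's formulae, with stress tensor $\mathcal J^2/4$, give
$$\partial_x(-\mathcal E)=\tfrac\alpha2,\qquad \delta(-\mathcal E)=\tfrac{\alpha^2+2\beta}4,\qquad \delta\log\det(\Delta_{\rm Dir})^{-1/2}=\tfrac{S_D}{12}.$$
So $\partial_x^2$ and $\delta$ both multiply the term of $u$ by $\alpha^2/4+\beta/2+S_D/12$. ∎

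For $F$ we use [Ang23, Theorem 1.4] with $\kappa=4$, which states the following. Let $\mathrm{LF}^{x,y}$ be the Liouville measure of $\mathbb H$ without potential and with insertions $B_{-1}(x)B_1(y)$. Sample $\phi_0$ from it and weld the two sides of $x$ according to $L$. Stop at a stopping time $\zeta$ of the resulting curve $\eta$, before $y$ is welded. Let $g_\zeta:\mathbb H\to\mathbb H\setminus\eta$ be the welding map, $x_\zeta$ the base of the curve, and $\phi_0=\phi_\zeta\circ g_\zeta+2\log|g_\zeta'|$. Then $(\phi_\zeta,\eta)$ has law
$$g_\zeta'(y)^{3/4}\;\mathrm{LF}^{x_\zeta,g_\zeta(y)}(d\phi)\;\mathrm{rSLE}_4(d\eta),$$
where $\mathrm{rSLE}_4$ is the law of reverse SLE stopped at $\zeta$.

**Lemma 5.3.** $(\partial_x^2+\delta)F=0$ *in the sense of distributions on $\{x\ne y\}$.*

*Proof.* Identify a collar of the root with $\overline{\mathbb H}\setminus U$, where $U$ is a disc in $\mathbb H$. Let $\Sigma'$ be the rest of the surface. Divide $F$ by the 25th power of the partition function $N$ of the disc. By (3.2), this normalised correlator is a constant times
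$$\mathrm{LF}^{x,y}\big[\Gamma\,e^{-V(\text{collar})}\big],\qquad \Gamma=\mathcal A_{\Sigma'}\Big[e^{-V}\prod B(p_j)\Big]\Big/\mathcal A_U[1].$$
The factor $\Gamma$ depends only on the trace on $\partial U$.

Welding preserves the area. It also removes equal lengths from two arcs with opposite constants. So it preserves $V$. Let $\Sigma_\zeta$ be obtained by attaching $\Sigma'$ along $g_\zeta(\partial U)$. Ang's theorem and (3.2) give, for the normalised correlators,
$$F(\Sigma,x,y)=\mathbb E\big[g_\zeta'(y)^{3/4}\,F(\Sigma_\zeta,x_\zeta,g_\zeta(y))\big].\tag{5.1}$$

The increment $b_t=x_t-x$ is a Brownian motion of variance $4t$. Let $\zeta$ be the minimum of $t$ and the exit time of $b$ from a small interval. Away from $x$,
$$g_\zeta(w)=w-\frac{2\zeta}{w-x}+O(\zeta\sup|b|+\zeta^2).$$
So for each path $b$, the map $(\Sigma,x,y)\mapsto(\Sigma_\zeta,x_\zeta,g_\zeta(y))$ is a local diffeomorphism. It acts on correlators as $1+b_\zeta\partial_x+\frac12b_\zeta^2\partial_x^2+2\zeta\delta$, with a remainder of mean $O(t^{3/2})$ in every $C^r$ norm.

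Multiply (5.1) by a test density and change variables by this diffeomorphism. Divide by $t$ and let $t\to0$. Only local boundedness of $F$ is used. ∎

### 5.4. Green's formula

By the three lemmas and a partition of unity, every smooth function $f$ of compact support in $\{x\neq y\}$ satisfies
$$\int\mathcal G\,F\,M\,\big(\partial_x^2f+2(\partial_x\log M)\,\partial_xf-\delta f\big)=0.\tag{5.2}$$

## 6. Collision of the two insertions

Use the angular coordinate of the collar of the root, take $h$ flat in it, and put $s=x-y$. There are two collisions, according to the label $a$ of the arc which survives. Near each of them we let $s$ take both signs, the short arc carrying the other label.

The function $\hat M=|s|^{1/2}M$ is smooth across $s=0$. Its value there is the partition function $M_a$ with label $a$ on the whole root. Put $\hat F(s)=|s|^{-1/2}F$. Let $\langle\cdot\rangle_a$ be the Liouville expectation with the marks $p_j$, all boundary potentials, and label $a$ on the root.

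**Proposition 6.1.** *The function $\hat F$ is continuous at $0$. There are universal real numbers $\kappa_s(k)$, even in $k$ and bounded as $s\to0$, such that*
$$\hat F(s)+\hat F(-s)-2\hat F(0)=-|s|\,\kappa_s(k)\,\langle B(y)\rangle_a+o(s)$$
*after integration over $y$ and over compact subsets of $\mathcal M$.*

*Proof.* Take $a=0$, since the other case replaces $k$ by $-k$. Centre a half-disc of fixed radius at $y$ and identify it with $\mathbb D^+$.

**Step 1: Girsanov.** Condition on the trace on the half-circle, and let $P\phi$ be its harmonic extension. The insertions multiply $e^\phi$ by $|\rho_s|$, where
$$\rho_s(z)=\frac{z-s}{z(1-sz)}=1+s(z-1/z)+O(s^2).$$
On the boundary, $\rho_s$ is negative exactly on the short arc. So the potential in $\mathbb D^+$ becomes $ik\int\rho_s\,dL+\mu\int|\rho_s|^2dA$. Call the total potential $V_s$. Then
$$\hat F(s)=(1+O(s^2))\,\big\langle e^{-(P\phi(s)-P\phi(0))/2}\,e^{-(V_s-V_0)}\big\rangle_a.$$
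Continuity follows by dominated convergence. In the symmetric difference, the term linear in $P\phi$ is $s$ times the expectation of a multiple of $e^{-V_s}-e^{-V_{-s}}$, so it is $o(s)$. It remains to study
$$\Xi=e^{-V_s}+e^{-V_{-s}}-2e^{-V_0}.$$

**Step 2: a pointwise expansion.** Let $\mathsf Z,\mathsf C$ be the integrals of Section 4.2 over $|z|<2|s|$, and $\mathsf Z',\mathsf C'$ those over the rest of $\mathbb D^+$. Let $A_*,L_*,V_*$ be the area, length and potential in $|z|<4|s|$. Put
$$\mathsf e^2=A_*+L_*^2+s^2\,(1+A+L^2+\mathsf Z'^2+\mathsf C').$$
By Cauchy–Schwarz,
$$V_{\pm s}=V_0\mp iks\mathsf Z+\mu s^2\mathsf C\pm\alpha+\beta_\pm,$$
with $|\alpha|\lesssim\mathsf e\,(1+\sqrt A+|s|\sqrt{\mathsf C})$ and $|\beta_\pm|\lesssim\mathsf e^2(1+|s|\sqrt{\mathsf C})$. Therefore, on $\{A_*\le1\}$,
$$\Xi=-2e^{-(V_0-V_*)}\,\mathsf N+O\Big(e^{-\mu A/4}\big(\mathsf e^2+\mathsf e\,(1\wedge|s\mathsf Z|)\big)\Big),\qquad \mathsf N=1-\cos(ks\mathsf Z)\,e^{-\mu s^2\mathsf C}.\tag{6.1}$$
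For small $\mathsf e$ this is Taylor's formula. For the other values of $\mathsf e$ it holds because $|\rho_s|\ge1/2$ on $|z|\ge4|s|$. For the same reason, on $\{A_*>1\}$ both $\Xi$ and the main term are $O(e^{-\mu(A-A_*)/4})$.

**Step 3: the main term.** Apply (4.3) with $e^{-T}=4|s|$. After rescaling, $\mathsf N$ is a fixed functional of the field in $\frac12\mathbb D^+$. By Lemma 4.3, the function $G(c',\psi')=e^{-c'}\mathbb E_{c'}[\mathsf N\mid\psi']$ has $L^p$ norm $\lesssim1+|c'|$.

The amplitude of $\Sigma\setminus\mathbb D^+$ obeys (3.3). By (4.1), the values of $|c'|/\sqrt T$ near $0$ or $\infty$ contribute uniformly little. So by Proposition 4.1(3) we may replace $\int K_TG$ by
$$\Psi(c,\psi)\int_0^\infty r_T(D)\int G(-D,\psi')\,d\mathbf P(\psi')\,dD,$$
with an error $o(1)$. The last integral is bounded, real, even in $k$ and universal. Since $\Psi$ is the amplitude of $B(y)$, this is the announced term.

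**Step 4: the errors.** The same computation, with $\mu/4$ in place of $\mu$, shows that $1\wedge s^2\mathsf Z^2$ has weighted expectation $O(|s|)$. With the first bound of Lemma 4.3, it shows that $\{A_*>1\}$ contributes $O(|s|T^{-1/2})$.

By Cauchy–Schwarz, it now suffices to show that $\int\mathsf e^2dy$ has weighted expectation $o(s)$. The $L^2$ bound for the truncated Hilbert transform gives, pathwise,
$$\int\mathsf e^2\,dy\lesssim|s|\Big(\sum_{|I|=|s|}L(I)^2+\int1\wedge\frac{|s|}{\operatorname{Im}z}\,dA\Big)+s^2(1+A+L^2),$$
where the intervals $I$ partition the root. The bracket tends to zero, since $L$ has no atoms and $A$ gives no mass to the boundary. It is dominated by $L^2+A$, which is integrable by Corollary 4.2. ∎

**Corollary 6.2.** *There is a universal even function $\kappa$ such that, for every $\chi\in C_c^\infty(\mathcal M)$,*
$$\kappa(k)\sum_a\int\chi\,\mathcal G\,M_a\oint\langle B(y)\rangle_a\,dy=\int\mathcal G\,F\,M\,\delta\chi .\tag{6.2}$$

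*Proof.* In (5.2) take $f=\chi\,\eta_\varepsilon(s)$. Here $\eta_\varepsilon=\eta(\cdot/\varepsilon)$, where $\eta$ is even, vanishes near $0$ and equals 1 outside $[-1,1]$. Both $2\partial_x\log M$ and $\delta s$ equal $-1/s$ plus a smooth function. So for some smooth $b$,
$$\int\mathcal G\,FM\,\eta_\varepsilon\,\delta\chi=\int\mathcal G\,\chi\,\hat F\hat M\,(\eta_\varepsilon''+b\,\eta_\varepsilon').$$
The functions $\eta_\varepsilon'$ and $s\eta_\varepsilon''$ are odd and bounded in $L^1$. Since $\hat F$ is continuous, we may drop $b$ and freeze $\hat M$ at $s=0$.

Proposition 6.1 then gives (6.2) up to $o(1)$, with $\kappa$ replaced by the bounded number $-\int_0^\infty s\,\kappa_s\,\eta_\varepsilon''\,ds$. Pass to a subsequence along which this number converges. ∎

## 7. Degenerations

### 7.1. The loop equation

**Proposition 7.1.** *There are universal constants $c_1,c_2,c_3>0$ such that, for $(g,n)\ne(0,0)$ and $J=(k_1,\dots,k_n)$,*
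$$\kappa(k)\,\omega_{g,n+1}(k,J)=c_1\,\omega_{g-1,n+2}(k,k,J)+c_2\sum{}'\,\omega_{g_1,|I|+1}(k,I)\,\omega_{g-g_1,n-|I|+1}(k,J\setminus I)-c_3\sum_j\mathcal D_j\omega_{g,n}.\tag{7.1}$$

*Proof.* **Step 1: the cutoff.** Let $e^{-\Lambda}$ be the norm of the canonical section of the boundary divisor of the moduli space of $X$, for some smooth Hermitian metric. In a chart, $\Lambda=\sum l_e$ plus a smooth function. Take $\chi=\varpi(\Lambda-R)$, where $\varpi$ decreases from 1 to 0 on $[0,1]$. As $R\to\infty$, the left side of (6.2) tends to the left side of (7.1).

The logarithmic form $d\Lambda$ corresponds to the quadratic differential $\delta\Lambda$. It is bounded in the plumbing metric. It tends to $-du^2$ deep inside a strip with longitudinal coordinate $u$, because $\delta\log q_e$ has leading term $dz^2/z^2$ at the node.

**Step 2: bounds.** Work in one chart. Enlarge the pieces, or cut new pieces of bounded length out of the necks, so that $x$ and $y$ lie inside pieces. In (3.3), $x$ lowers $\sigma$ by $1/2$ and $y$ raises it by $1/2$.

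Thus the old pieces have $\sigma\ge1/2$, and so does a new piece containing $y$ alone. These pieces absorb polynomials in their zero modes, and each neck joining two of them contributes $T^{-3/2}$. Integrating over the position of $y$ on a neck preserves this rate. There remain the following cases, where $T$ is the length of the original neck containing $x$.

(a) *The points $x,y$ lie in the same new piece, or at the end of a boundary cylinder.* Then $\sigma=0$ for that piece. By (4.2), the integral over positions is $O(T^{-1/2})$.

Otherwise $x$ lies alone in a new piece of a strip, with zero mode $c_x$. The matter integer $m$ changes by one at $x$, so $m\ne0$ on at least one side. Let that side have length $u$ and end at the zero mode $c'$. Its weight is at most
$$e^{-u/4}\,e^{-c_x/2}\,p_u(c'-c_x)=e^{-c'/2}\,p_u(c'-c_x-u).\tag{7.2}$$

(b) *A side with $m\ne0$ ends at an old piece.* That piece absorbs $e^{-c'/2}$ and keeps an exponent at least $1/2$. Let the other side have length $T_1$ and end at the zero mode $c$. By (4.2) the weight is $\lesssim T_1^{-1/2}p_{2(T_1+u)}(c'-c-u)$, up to polynomials. The integral over positions is again $O(T^{-1/2})$.

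(c) *The only side with $m\ne0$ ends at a new piece containing $y$.* The strip then consists of three parts, of lengths $T_1,u,T_3$, with $|m|=0,1,0$. The factor $e^{-c_y/2}$ in (7.2) cancels the factor $e^{c_y/2}$ of the insertion at $y$. By (4.2) the weight is
$$\lesssim(T_1T_3)^{-1/2}\,p_{2T}(c''-c-u),\tag{7.3}$$
up to polynomials in the zero modes $c,c''$ at the two ends. Its integral over positions is bounded.

The integral of $T_e^{-1/2}\prod_{e'\ne e}T_{e'}^{-3/2}$ over $\{R\le\Lambda\le R+1\}$ tends to zero. So only case (c) survives. By dominated convergence we may compute its limit as $T\to\infty$ with all the other moduli fixed.

**Step 3: the limit.** By the Gaussian bounds leading to (7.3), we may assume that $T_1/T$ lies in a compact subset of $(0,1)$. We may also assume that $u$, $|c_x|$ and $|c_y|$ are comparable to $\sqrt T$. By Proposition 4.1(3), only $c_x=-D<0$ and $c_y=-D'<0$ contribute, and the outer parts give $\Psi\,r_{T_1}(D)$ and $\Psi\,r_{T_3}(D')$.

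By Proposition 4.1(4), the middle part gives $p_u(D-D'-u)$. Its integral in $u$ tends to $\mathbf 1_{D>D'}$. In the pieces around $x$ and $y$ the potential tends to zero, and the variables $\psi$ decouple from the rest. These pieces therefore give universal positive constants. By reflection symmetry the constants do not depend on the side of the strip or on the sign of the jump. Finally,
$$\int_0^1d\tau\int_{D>D'>0}r_\tau(D)\,r_{1-\tau}(D')\,dD\,dD'=\frac12 .$$
So the strip is replaced by a universal multiple of $\Psi\otimes\Psi$, that is, by two marks.

Homotopy classes of the matter field with $m=0$ at the ends of the strip correspond bijectively to homotopy classes on the cut surface. With Lemma 3.1, the limit is a positive constant times the amplitude of the cut surface. The constant depends only on which of the three cases below occurs.

**Step 4: the sum over strips.** Suppose that both sides of the strip lie on the root. Cutting splits the root into two circles, each with one mark. The side which carries $x$ orders them. If $y$ is on the same side as $x$, the two circles have equal labels. If $y$ is on the other side, their labels differ. So each of the four pairs of labels occurs equally often. Non-separating strips give the first term of (7.1), and separating strips give the second. Discs are excluded by stability.

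Suppose that the strip joins the root to the $j$-th boundary. Then $x$ and $y$ are on the same side. The condition $m=0$ forces the outer arc of the root to have label $a_j$. Cutting gives one circle with three marks. If $a_j=0$, a circle of length $\ell$ has weight
$$\ell\int_0^\ell(\ell-v)\,e^{-ikv-ik_j(\ell-v)}\,dv=-\partial_{k_j}\frac{\ell e^{-ik\ell}-\ell e^{-ik_j\ell}}{k-k_j}.$$
For $a_j=1$ the same formula holds with the signs of the exponents reversed. This is the third term. ∎

### 7.2. Shrinking a boundary

**Proposition 7.2.** *Let $g\ge2$, and let $\nu_g$ be the positive measure with Fourier transform $\omega_{g,1}$. Let $\Theta\ge0$ be a nonzero function in $C_c^\infty(0,\infty)$. There is a constant $C_\Theta>0$, independent of $g$ and $\mu$, such that*
$$\lim_{\varepsilon\to0}\frac1\varepsilon\int\Theta(\lambda/\varepsilon)\,\nu_g(d\lambda)=-C_\Theta\,Z_g'(\mu).$$

*Proof.* The left side is the amplitude of the unmarked surface with the insertion $\Theta_1(\ell/\varepsilon)$, where $\Theta_1(v)=v\Theta(v)$. We have $\Theta_1(v)\lesssim v^{1/4}\wedge v^{-1/4}$.

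In a chart with no boundary cylinder, the boundary meets some piece. The factor $(\ell/\varepsilon)^{-1/4}$ lowers the exponent $\sigma$ of that piece by $1/4$. So the chart contributes $O(\varepsilon^{1/4})$.

In the other charts, take the last unit of the boundary cylinder as a piece. The $L^p$ norm of its amplitude is $\lesssim e^{-|c'-\log\varepsilon|/4}$. As $\varepsilon\to0$ its area becomes negligible, so the amplitude converges to a universal function of $c'-\log\varepsilon$ and $\psi'$.

By (4.1), $\int\|K_T(c,c')\|_q\,dT\lesssim(1+|c|)^2$. As $c'\to-\infty$ this integral concentrates on $T\asymp c'^2$. Since $\int_0^\infty r_T(D)\,dT$ does not depend on $D$, Proposition 4.1(3) shows that $\int K_T\,dT$ converges to a multiple of $\Psi$.

The other necks are dominated by $\prod T_e^{-3/2}$. By Lemma 3.1, the limit is a universal multiple of the closed amplitude with one bulk mark, which is proportional to $-Z_g'$. ∎

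## 8. Proof of Theorems 1.1 and 1.2

### 8.1. The spectral curve

Put $f=\omega_{0,1}$. For $(g,n)=(0,1)$, equation (7.1) reads
$$\kappa(a)\,\omega_{0,2}(a,b)=-c_3\,\frac{f(a)-f(b)-(a-b)f'(b)}{(a-b)^2}.$$
Since $\omega_{0,2}(0,0)>0$ and $f''(0)<0$, the function $\kappa$ is smooth and positive near 0. The symmetry of $\omega_{0,2}$ gives, for all real $a,b$,
$$\kappa(b)\big[f(a)-f(b)-(a-b)f'(b)\big]=\kappa(a)\big[f(b)-f(a)-(b-a)f'(a)\big].\tag{8.1}$$

Work first near 0. Applying $\partial_a^2\partial_b^2$ shows that $\kappa''$ is proportional to $f''$. The terms of order $(a-b)^3$ give $\kappa f'''+3\kappa'f''=0$. So $\kappa^3f''$ and $\kappa^3\kappa''$ are constant. Since $\kappa$ is even,
$$\kappa^2=\kappa(0)^2+\beta k^2,\qquad -f''\propto(\kappa(0)^2+\beta k^2)^{-3/2}.$$

Now $-f''$ is the Fourier transform of a positive measure which is not concentrated at 0. Hence $\beta>0$. A characteristic function which is analytic near 0 is determined by its germ there. So the formula for $f''$ holds on all of $\mathbb R$. Equation (8.1) with $b=0$ then determines $\kappa$ on $\mathbb R$.

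We conclude that for some $\tau<0$, the functions $\kappa$ and $-f$ are positive multiples of $\mathsf y(k)=\sqrt{k^2-4\tau}$, the latter up to an additive constant. Shifting $\phi$ by a constant shows that $\tau=-\tau_1\mu$, and that $\kappa/\mathsf y$ does not depend on $\mu$.

### 8.2. Proof of Theorem 1.2

Divide $\omega_{g,n}$ by $\mathsf a'\mathsf b'^{\,g}\mathsf c'^{\,n}$. The three positive constants can be chosen so that (7.1) holds with $\kappa=\mathsf y$ and $c_1=c_2=c_3=1$. Then $\omega_{0,1}=-\theta\,\mathsf y/2$ for some $\theta>0$.

By (1.1), the functions $\omega^*_{g,n}=(-1)^{g+n+1}W_{g,n}$ satisfy the same recursion with $\theta=1$. Here we use that $\mathcal D_j$ annihilates affine functions. Therefore $\omega_{0,2}=\theta\,\omega^*_{0,2}$ and
$$\omega_{0,3}(k,k_1,k_2)=\theta\,\omega^*_{0,3}(k,k_1,k_2)+2\theta(\theta-1)\,\frac{\omega^*_{0,2}(k,k_1)\,\omega^*_{0,2}(k,k_2)}{\mathsf y(k)}.$$

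Both $\omega_{0,3}$ and $\omega^*_{0,3}$ are symmetric. The last fraction is not. Indeed $\omega^*_{0,2}(k,0)\sim1/(2k^2)$, so the fraction decays like $k^{-5}$ at $(k,0,0)$ and like $k^{-2}$ at $(0,k,0)$. Hence $\theta=1$.

Since $\mathsf y$ does not vanish on $\mathbb R$, induction on $2g+n$ gives $\omega_{g,n}=\omega^*_{g,n}$. ∎

### 8.3. Proof of Theorem 1.1

The Harer–Zagier formula [HZ86] states that $W_{g,1}(x)=\sum_m\epsilon_g(m)\,\tau^{m+1-2g}x^{-2m-1}$ for large $x$, where
$$\epsilon_g(m)=\binom{2m}mR_g(m),\qquad R_g(m)=\frac{m(m-1)\cdots(m-2g+1)}{m+1}\;[v^{2g}]\Big(\frac{v/2}{\tanh(v/2)}\Big)^{m+1}.$$
For $g\ge1$, the function $R_g$ is a polynomial with $R_g(0)=0$ and $R_g'(0)=-B_{2g}/(2g)$. Hence
$$W_{g,1}(k)=\tau^{1-2g}\,R_g(\tau\partial_\tau)\,(k^2-4\tau)^{-1/2}.$$

For $\tau<0$ we have $\int_{\mathbb R}\tau\partial_\tau(k^2-4\tau)^{-1/2}\,dk=-1$. The higher powers of $\tau\partial_\tau$ therefore integrate to zero, and
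$$\int_{\mathbb R}(-1)^g\,W_{g,1}(k)\,dk=\frac{|B_{2g}|}{2g}\,|\tau|^{1-2g}.$$

By Theorem 1.2 and Fourier inversion, $\nu_g$ has a continuous density. Its value at 0 is a constant times $\mathsf b'^{\,g}(\tau_1\mu)^{1-2g}|B_{2g}|/(2g)$. By Proposition 7.2, this value is a universal multiple of $-Z_g'(\mu)$.

Shifting $\phi$ by a constant shows that $Z_g(\mu)=Z_g(1)\,\mu^{2-2g}$. Therefore
$$Z_g(\mu)=\frac{-\mu Z_g'(\mu)}{2g-2}=\mathsf a\,\mathsf b^{\,g}\,\frac{|B_{2g}|}{2g(2g-2)}\,\mu^{2-2g}.\qquad∎$$
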